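\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\mR{{\mathbb R}}
\def\mC{{\mathbb C}}
\def\mW{{\mathbb W}}
\def\mZ{{\mathbb Z}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\bx{{\mathbf x}}
\def\bB{{\mathbf B}}
\def\sE{{\mathscr E}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cV{{\mathcal V}}
\def\dif{{\rm d}}
\def\e{{\rm e}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}
\def\hel{{\mathsf h}}
\def\div{{\rm div}}

\begin{document}

\title[Propagation of chaos for kernels of finite energy]{Propagation of chaos for distribution dependent SDEs with kernels of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

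\begin{abstract}
We study the distribution dependent SDE
$$
\dif X_t=\Big(\int b_t(X_t,y)\mu_t(\dif y)\Big)\dif t+\dif W_t,\qquad \mu_t={\rm Law}(X_t),
$$
for a kernel $b$ that is only assumed to be Borel measurable. A solution has finite energy if $b\in L^2(\dif t\,\mu_t\otimes\mu_t)$. We prove that there is at most one such solution, and that it exists if and only if the $N$-particle system satisfies the corresponding a priori bound. In that case the law of the whole particle system is contiguous to the law of $N$ independent copies of $X$. This gives propagation of chaos for $o(N)$ particles in total variation on path space, and a central limit theorem. If the drift is square integrable but the energy is infinite, the two laws are asymptotically singular. For $|b_t(x,y)|\leq h(x-y)$ with $h\in L^p$, the threshold for propagation of chaos is $p=2$ in every dimension $d\geq2$, rather than the Krylov--R\"ockner exponent $p=d$.
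\end{abstract}

\maketitle

\section{Introduction}

Fix $T>0$, a probability measure $\nu$ on $\mR^d$ and a Borel function $b:\mR_+\times\mR^d\times\mR^d\to\mR^d$. We are concerned with the distribution dependent SDE (DDSDE)
\begin{align}\label{SDE}
\dif X_t=\Big(\int b_t(X_t,y)\mu_t(\dif y)\Big)\dif t+\dif W_t,\qquad \mu_t={\rm Law}(X_t),\quad\mu_0=\nu,
\end{align}
and with the particle system
\begin{align}\label{PS}
\dif X^{N,i}_t=u^i_t\,\dif t+\dif W^i_t,\qquad u^i_t:=\frac1N\sum_{j\neq i}b_t(X^{N,i}_t,X^{N,j}_t),\qquad 1\leq i\leq N,
\end{align}
whose initial values are independent with law $\nu$. R\"ockner and Zhang \cite{RZ} carried the theory of Krylov and R\"ockner \cite{KR} over to \eqref{SDE}. They proved strong well-posedness when
\begin{align}\label{KRc}
|b_t(x,y)|\leq h_t(x-y),\qquad h\in L^q_t(L^p_x),\qquad \tfrac dp+\tfrac2q<1,
\end{align}
even with a localized $L^p$-norm, and they asked whether $X^{N,1}$ converges in law to $X$. Behind this lies a more general question: which kernels, with no structure at all, propagate chaos?

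\medskip

Bounded measurable kernels were treated by Jabin and Wang \cite{JW1} and by Lacker \cite{La1}, who later found the optimal rate \cite{La2}. Under \eqref{KRc} the question of \cite{RZ} was answered by Toma\v sevi\'c \cite{To}, using the partial Girsanov transforms of \cite{JTT}, and by Hoeksema, Holding, Maurelli and Tse \cite{HHMT}. Hao, R\"ockner and Zhang \cite{HRZ} obtained strong convergence. Recently Hao, Zhang and Zhao \cite{HZZ} proved entropy bounds and a central limit theorem for kinetic equations with kernels in a Kato class. See also \cite{Ca,CRT}. The proofs for singular kernels in \cite{To,HHMT,HRZ,HZZ} use exponential moments of $\int|b|^2\dif t$, and these are not available for supercritical kernels.

More singular kernels have been reached in two ways. One uses special structure, such as antisymmetry, a divergence condition or a gradient form \cite{FHM,JW2,BJW,FW}. The other is the duality method of Bresch, Duerinckx and Jabin \cite{BDJ}. It covers square integrable convolution kernels, and for second order systems it has been taken beyond $L^2$ in \cite{DJ,NN}. It concerns one-time marginals of suitable weak solutions of the Liouville equation, and it needs regularity of the limiting density.

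\medskip

In this paper we make no assumption on $b$ or $\nu$. A solution of \eqref{SDE} is identified with its law $\mu$ on path space, and the integral in \eqref{SDE} is required to converge absolutely for $\dif t\,\mu_t(\dif x)$-almost all $(t,x)$. The \emph{energy} of $\mu$ is
$$
\sE(\mu):=\int_0^T\!\!\iint|b_t(x,y)|^2\mu_t(\dif x)\mu_t(\dif y)\dif t .
$$
In this generality \eqref{PS} may have no global solution, so we allow solutions to be stopped. Put $\Xi_t:=\sum_i\int_0^t|u^i_s|^2\dif s$.

\begin{definition}\label{Def}
A \emph{solution} of \eqref{PS} is a continuous adapted process $X^N$ on $[0,T]$, defined on some filtered probability space with independent Brownian motions $W^i$, together with a stopping time $\zeta\leq T$ such that \eqref{PS} holds on $[0,\zeta]$ and $\Xi_\zeta<\infty$ a.s. A sequence of solutions is \emph{admissible} if
$$
\bP(\zeta<T,\ \Xi_\zeta<N^2)\to0\qquad\text{as }N\to\infty.
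$$
\end{definition}

Global weak solutions with a.s.\ square integrable drift are admissible, with $\zeta=T$. So is any weak solution, exploding or not, along which $\Xi$ does not jump to $+\infty$: stop it when $\Xi$ reaches $N^2$. We write $P_N$ for the law of $X^N$ and $P_{N,k}$ for the law of its first $k$ components. We also set
$$
\sE^N:=\frac1{N^2}\sum_{i\neq j}\int_0^T|b_t(X^{N,i}_t,X^{N,j}_t)|^2\dif t\quad\text{on }\{\zeta=T\},
$$
and $\sE^N:=\infty$ on $\{\zeta<T\}$. Our main result is the following.

\begin{theorem}\label{Th1}
Let $b$ be any Borel kernel and $\nu$ any initial law. DDSDE \eqref{SDE} has at most one solution of finite energy. It has one if and only if there are solutions of \eqref{PS} such that
\begin{align}\label{apriori}
\limsup_{N\to\infty}\bP(\sE^N\leq L)>0\quad\text{for some }L<\infty.
\end{align}
If $\mu$ is a solution of finite energy, then admissible sequences exist, and each of them has the following properties.
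\begin{enumerate}[{\rm (i)}]
\item $\bP(\zeta=T)\to1$, and $P_N$ and $\mu^{\otimes N}$ are mutually contiguous: for any Borel sets $G_N$ of paths, $P_N(G_N)\to0$ if and only if $\mu^{\otimes N}(G_N)\to0$.
\item There are $\eps_N\to0$ such that for all $1\leq k\leq N$,
$$
\|P_{N,k}-\mu^{\otimes k}\|_{TV}\leq 4^{\sE(\mu)}\sqrt{k/N}+\eps_N.
$$
\item For every path functional $\varphi\in L^2(\mu)$ with mean zero, $N^{-1/2}\sum_i\varphi(X^{N,i})$ converges in law to a centered Gaussian variable with variance $\|(I-\cV)^{-1}\varphi\|^2_{L^2(\mu)}$, where $\cV$ is the operator \eqref{V}.
\item Suppose that the SDE obtained by freezing $\mu_t$ in \eqref{SDE} has a strong solution with law $\mu$. Let $\bar X$ be this solution, driven by $(X^{N,1}_0,W^1)$. Then $\sup_{t\leq T}|X^{N,1}_t-\bar X_t|\to0$ in probability.
\end{enumerate}
\end{theorem}

Finite energy is also necessary for contiguity, and there is no intermediate behaviour.

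\begin{theorem}\label{Th2}
Let $\mu$ be a solution of \eqref{SDE} whose drift belongs to $L^2(\dif t\,\mu_t)$, and suppose that $\sE(\mu)=\infty$. Then there are Borel sets $G_N$ such that $\mu^{\otimes N}(G_N)\to1$, while $\bP(X^N\in G_N,\ \zeta=T)\to0$ for any solutions of \eqref{PS}.
\end{theorem}

We now return to the class \eqref{KRc} and replace it by
\begin{enumerate}[{\bf (H$^b_2$)}]
\item $|b_t(x,y)|\leq h_t(x-y)+g_t$, where $h\in L^2_{loc}(\mR_+;L^2(\mR^d))$ and $g\in L^2_{loc}(\mR_+)$.
\end{enumerate}
This holds whenever $|b_t(x,y)|\leq h_t(x-y)$ with $h\in L^q_t(L^p_x)$ and $p,q\geq2$, whatever the dimension.

\begin{theorem}\label{Th3}
Assume {\bf (H$^b_2$)}, and let $\nu$ have a density $\rho_0\in L^2(\mR^d)$.
\begin{enumerate}[{\rm (i)}]
\item There are $T^*\in(0,\infty]$ and a solution $\mu$ of \eqref{SDE} on $[0,T^*)$ whose densities $\rho_t$ are locally bounded in $L^2$. If $T^*<\infty$, then $\|\rho_t\|_2\to\infty$ as $t\uparrow T^*$. For every $T<T^*$ the energy is finite, so Theorem \ref{Th1} applies. If $\div_xb_t(x,y)\geq-c_t$ in the sense of distributions for some $c\in L^1_{loc}(\mR_+)$, then $T^*=\infty$.
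\item Suppose also that $\rho_0$, $g_t$ and $\|h_t\|_2$ are bounded, and let $T<T^*$. Let $\tilde b$ be any bounded kernel with $|\tilde b_t(x,y)|\leq h_t(x-y)+g_t$, and let $\tilde P_{N,k}$ be the law of $k$ particles of \eqref{PS} with kernel $\tilde b$. Then
$$
H(\mu^{\otimes k}\,|\,\tilde P_{N,k})\leq Ck\bigg(\frac1N+\int_0^T\!\!\int\Big|\int(\tilde b_t-b_t)(x,y)\mu_t(\dif y)\Big|^2\mu_t(\dif x)\dif t\bigg),
$$
where $C$ does not depend on $\tilde b$, $k$ or $N$.
\end{enumerate}
\end{theorem}

The exponent $2$ cannot be lowered, even if one asks only for convergence in law.

\begin{theorem}\label{Th4}
Let $d\geq2$ and $T=1$. There are a locally bounded vector field $K\in\bigcap_{1\leq p<2}L^p(\mR^d)$ and a smooth bounded initial density with the following properties. For $b_t(x,y)=K(x-y-\alpha te_1)$ and $\alpha\in\{0,10\}$, system \eqref{PS} has a unique global strong solution for every $N$, and \eqref{SDE} has a solution $\mu$ with bounded density and bounded drift. However,
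\begin{enumerate}[{\rm (i)}]
\item for $\alpha=0$, the pair $(X^{N,1},X^{N,2})$ does not converge in law to $\mu\otimes\mu$;
\item for $\alpha=10$, the particle $X^{N,1}$ does not converge in law to $\mu$.
\end{enumerate}
\end{theorem}

\begin{example}
(a) Under \eqref{KRc}, the solution constructed in \cite{RZ} has finite energy. To see this, apply Krylov's estimate to $h_t^2(\cdot-Y_t)$, conditionally on an independent copy $Y$.

(b) Theorem \ref{Th3} covers $|b_t(x,y)|\leq C(1+|x-y|^{-\gamma})$ for all $\gamma<d/2$, whereas \eqref{KRc} needs $\gamma<1$. This includes supercritical attractive Riesz kernels of any strength, up to the blow-up time of the limit equation.

(c) If $b$ has polynomial growth, it suffices that $\mu_t$ has enough moments. No monotonicity or continuity is needed, and the particle system may explode for every $N$.

(d) We prove Theorems \ref{Th1} and \ref{Th2} for path dependent kernels and labelled particles. They therefore apply to kinetic equations. There the energy is finite as soon as the force is in $L^2+L^\infty$ and the spatial density is in $L^2_{t,x}$.
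\end{example}

\begin{remark}
The Biot--Savart and Coulomb kernels have infinite energy for bounded continuous densities. They are not covered by Theorem \ref{Th1}, and Theorem \ref{Th2} shows that its conclusion (i) fails for them. We give no rate for $\eps_N$ in general. For bounded kernels the rate $\sqrt{k/N}$ is not optimal \cite{La2}.
\end{remark}

The proof compares $P_N$ with $\mu^{\otimes N}$ by one Girsanov transform of all $N$ particles. Sznitman \cite{Sz} and Shiga and Tanaka \cite{ST} used this transform to prove central limit theorems for bounded kernels, and the variance in (iii) has the form they found. The passage from a bounded entropy to chaos for $o(N)$ particles is as in Ben Arous and Zeitouni \cite{BZ}.

For singular kernels the obstacle has been that the quadratic variation $A$ of the Girsanov exponent has no exponential moments. We stop when $A$ reaches a level $L$, apply the entropy inequality as in \cite{JW1,Ja}, and let $N\to\infty$ \emph{before} $L\to\infty$. Only bounded functions of $A$ then occur. Under $\mu^{\otimes N}$, square integrability alone makes $A$ converge in law to the squared norm of a Gaussian vector. The limit has the exponential moments that $A$ lacks, and the resulting bound does not depend on $L$. Uniqueness for \eqref{SDE} is a by-product, because two solutions of finite energy are limits of the same particle system.

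\medskip

Section 2 contains the framework and four lemmas. In Section 3 we construct a solution from \eqref{apriori}. Section 4 proves contiguity, propagation of chaos and uniqueness. Section 5 completes the proofs of Theorems \ref{Th1} and \ref{Th2}. Section 6 gives a non-asymptotic estimate, and Section 7 contains the proofs of Theorems \ref{Th3} and \ref{Th4}.

\medskip

We use the following notation.
\begin{itemize}
\item $\|P-Q\|_{TV}:=\sup_G|P(G)-Q(G)|$, and $H(P|Q)$ is the relative entropy.
\item $\hel^2(P,Q):=\int(\sqrt{\dif P}-\sqrt{\dif Q})^2$ is the squared Hellinger distance.
\item $\bE_P$ is expectation under $P$. Filtrations are augmented when necessary.
\item $C$ is a constant that may change from line to line.
\end{itemize}

\section{Preliminaries}

Let $S$ be a Polish space of labels and put $\mC:=S\times C([0,T];\mR^d)$. For $x\in\mC$ we denote by $x_t$ the position at time $t$. The $\sigma$-field $\cB_t$ is generated by the label and by $(x_s)_{s\leq t}$, and $\nu$ is the law of the label and of $x_0$. In Sections 2--6 a \emph{kernel} is a progressively measurable map
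$$
b:[0,T]\times\mC\times\mC\to\mR^d.
$$
The introduction corresponds to the case where $S$ is a point and $b_t(x,y)$ depends only on $(x_t,y_t)$. For a kinetic equation, $x_t$ is the velocity and the label is the initial position.

For a probability measure $\mu$ on $\mC$ we put
$$
B_t(x):=\int b_t(x,y)\mu(\dif y),\qquad \bar b_t(x,y):=b_t(x,y)-B_t(x),
$$
with $B_t(x):=0$ where the integral does not converge absolutely. Then $\mu$ solves \eqref{SDE} if its initial law is $\nu$, the integral converges absolutely $\dif t\otimes\mu$-a.e., and
$$
W^\mu_t(x):=x_t-x_0-\int_0^tB_s(x)\dif s
$$
is a $\cB_t$-Brownian motion under $\mu$. We write
$$
e(t):=\iint|b_t|^2\dif\mu\,\dif\mu,\qquad \cH:=L^2([0,T]\times\mC,\dif t\otimes\mu;\mR^d),\qquad Q_N:=\mu^{\otimes N}.
$$
We regard $u=(u^i)_{i\leq N}$ and $\Xi$ as functionals of $\bx=(x^1,\dots,x^N)\in\mC^N$.

We shall use the following standard inequalities. For bounded $\Phi$ and measurable $G$,
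\begin{align}
&\bE_P\Phi\leq H(P|Q)+\log\bE_Q\e^\Phi,\qquad P(G)\leq\frac{H(P|Q)+\log2}{\log(1/Q(G))},\label{DV}\\
&2\|P-Q\|_{TV}^2\leq H(P|Q),\qquad \hel^2(P,Q)\leq H(P|Q).\label{Pin}
\end{align}
For square integrable $\Phi$, the Cauchy--Schwarz inequality gives
\begin{align}\label{Hel}
|\bE_P\Phi-\bE_Q\Phi|^2\leq2\hel^2(P,Q)\big(\bE_P|\Phi|^2+\bE_Q|\Phi|^2\big).
\end{align}
If $P$ is an exchangeable law on $\mC^N$ with $k$-th marginal $P^k$, then
\begin{align}\label{Sub}
H(P^k|m^{\otimes k})\leq\tfrac{2k}NH(P|m^{\otimes N})
\end{align}
for every probability measure $m$ on $\mC$.

The next lemma collects well-known consequences of Girsanov's theorem; see \cite[Chapter 7]{LS} and \cite{La2}. It holds in any dimension and on any interval $[0,t]$.

\begin{lemma}\label{Gir}
Let $X=X_0+\int_0^\cdot\alpha_s\dif s+W$, where $\alpha$ is progressive and $\int_0^T|\alpha|^2\dif t<\infty$ a.s. Let $\mW$ be the law of $X_0+W$. Let $\beta$ be a progressive functional with $\int_0^T|\beta|^2\dif t\leq n$ on every path.
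\begin{enumerate}[{\rm (i)}]
\item ${\rm Law}(X)\ll\mW$.
\item The equation $\dif Y=\beta(Y)\dif t+\dif W$, with $Y_0$ distributed as $X_0$, has a weak solution. Its law $\Pi$ is unique, and $\int(\dif\Pi/\dif\mW)^2\dif\mW\leq\e^n$.
\item $H({\rm Law}(X)|\Pi)\leq\frac12\bE\int_0^T|\alpha_t-\beta_t(X)|^2\dif t$.
\end{enumerate}
\end{lemma}

From now on $\mW$ is the law on $\mC$ of Brownian motion with initial law $\nu$. For $n>0$ the drift $u^{(n)}_t:=u_t\1_{\{\Xi_t<n\}}$ satisfies $\int_0^T|u^{(n)}|^2\dif t\leq n$ on every path. Let $\Pi^n$ be the law on $\mC^N$ given by Lemma \ref{Gir}(ii) for this drift. The following lemma compares an arbitrary solution with $\Pi^n$.

\begin{lemma}\label{Comp}
For every solution $(X,\zeta)$ of \eqref{PS} and every Borel set $G\subset\{\Xi_T<n\}$,
$$
0\leq\Pi^n(G)-\bP(X\in G,\ \zeta=T)\leq\bP(\zeta<T,\ \Xi_\zeta<n).
$$
\end{lemma}

\begin{proof}
Let $D:=\{\zeta<T,\ \Xi_\zeta<n\}$ and $\sigma:=\zeta\wedge\inf\{t:\Xi_t(X)\geq n\}$. Define $\hat X_t:=X_{t\wedge\sigma}+W_t-W_{t\wedge\sigma}$. This process has drift $u^{(n)}(\hat X)\1_{[0,\sigma)}$. Let $\bP'$ have as density with respect to $\bP$ the stochastic exponential of $\int_\sigma^\cdot u^{(n)}(\hat X)\cdot\dif W$. Under $\bP'$ the drift of $\hat X$ is $u^{(n)}(\hat X)$, so its law is $\Pi^n$.

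Since $\Xi(X)$ is continuous on $[0,\zeta]$, outside $D$ we have either $\Xi_\sigma=n$ or $\sigma=\zeta=T$. In both cases the density equals one. Hence $\bP'=\bP$ on $D^c$, and $\bP'(D)=\bP(D)$. The same alternative shows that $\{\hat X\in G\}\setminus D=\{X\in G,\ \zeta=T\}$. Therefore
$$
\Pi^n(G)=\bP(X\in G,\ \zeta=T)+\bP'(\{\hat X\in G\}\cap D),
$$
and the claim follows.
\end{proof}

Next we identify the limit of the quadratic functionals that appear in Girsanov's formula.

\begin{lemma}\label{Quad}
Let $f\in L^2(\dif t\otimes\mu\otimes\mu;\mR^d)$ satisfy $\int f_t(x,y)\mu(\dif y)=0$, and put
$$
A^N(f):=\frac1{N^2}\sum_i\int_0^T\Big|\sum_{j\neq i}f_t(x^i,x^j)\Big|^2\dif t.
$$
Under $Q_N$, $A^N(f)$ converges in law to $\sum_k\lambda_k\gamma_k^2$. Here the $\gamma_k$ are independent standard Gaussian variables, $\lambda_k\geq0$ and $\sum_k\lambda_k=\|f\|^2$. In particular, if $\|f\|^2\leq1/4$, then for every $L<\infty$,
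\begin{align}\label{expmom}
\limsup_{N\to\infty}\bE_{Q_N}\exp\big(A^N(f)\wedge L\big)\leq\sqrt2.
\end{align}
\end{lemma}

\begin{proof}
The kernel $f$ defines a Hilbert--Schmidt operator from $L^2(\mu)$ to $\cH$ which vanishes on constants. Its singular value decomposition reads
$$
f_t(x,y)=\sum_k\sqrt{\lambda_k}\,f^k_t(x)e_k(y),
$$
where $(f^k)$ is orthonormal in $\cH$, and $(e_k)$ is orthonormal and centered in $L^2(\mu)$. The functional $\sqrt{A^N}$ is a seminorm, and $\bE_{Q_N}A^N(f)=\frac{N-1}N\|f\|^2$ by orthogonality. So it suffices to treat a finite sum.

With $S_k:=N^{-1/2}\sum_je_k(x^j)$ we have
$$
A^N(f)=\frac1N\sum_i\int_0^T\Big|\sum_k\sqrt{\lambda_k}\,f^k_t(x^i)\Big(S_k-\frac{e_k(x^i)}{\sqrt N}\Big)\Big|^2\dif t.
$$
Since $e_k\in L^2(\mu)$, $\max_i|e_k(x^i)|/\sqrt N\to0$ in probability. By the law of large numbers, $\frac1N\sum_i\int_0^Tf^k_t(x^i)\cdot f^l_t(x^i)\dif t\to\delta_{kl}$. By the central limit theorem, $(S_k)$ converges in law to $(\gamma_k)$. This proves the first claim.

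The function $a\mapsto\e^{a\wedge L}$ is bounded and continuous on $\mR_+$, and
$$
\bE\exp\sum_k\lambda_k\gamma_k^2=\prod_k(1-2\lambda_k)^{-1/2}\leq(1-2\|f\|^2)^{-1/2}.
$$
This gives \eqref{expmom}.
\end{proof}

The last lemma is a Hilbert space version of the Kolmogorov--Rogozin inequality. We follow Esseen's proof \cite{Es}.

\begin{lemma}\label{Ball}
Let $v_1,\dots,v_n$ be $\mR^d$-valued measurable functions on a finite measure space, and let $\|\cdot\|\in[0,\infty]$ be the $L^2$-norm. Let $\epsilon_j$ be independent uniform signs. For $r>0$ put $\Sigma:=\sum_j1\wedge(\|v_j\|^2/r^2)$. Then
$$
\bP\Big(\Big\|\sum_j\epsilon_jv_j\Big\|\leq r\Big)\leq C\Sigma^{-1/2},
$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We may take $r=1$. By restricting to the set $\{\max_j|v_j|\leq M\}$ and letting $M\to\infty$, we may assume that all norms are finite. We also discard the $v_j$ of norm zero. Let $\gamma$ be a standard Gaussian vector in the span of the $v_j$. The probability is at most
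$$
\e^{1/2}\,\bE\,\e^{-\|\sum\epsilon_jv_j\|^2/2}=\e^{1/2}\,\bE\prod_j\cos\langle\gamma,v_j\rangle.
$$
Apply H\"older's inequality with exponents $p_j:=\Sigma/(1\wedge\|v_j\|^2)$. Since $|\cos s|\leq\exp(-\frac12{\rm dist}(s,\pi\mZ)^2)$, summing over the periods gives
$$
\bE|\cos\langle\gamma,v_j\rangle|^{p_j}\leq C\big(p_j(1\wedge\|v_j\|^2)\big)^{-1/2}=C\Sigma^{-1/2}.
$$
The lemma follows because $\sum_j1/p_j=1$.
\end{proof}

\section{Existence of solutions with finite energy}

\begin{theorem}\label{Exist}
If \eqref{apriori} holds, then \eqref{SDE} has a solution of finite energy.
\end{theorem}

\begin{proof}
Along a subsequence we have $\bP(\sE^N\leq L)\geq c>0$. Let $\tilde P_N$ be the law of $X^N$ conditioned on this event, symmetrized in the $N$ particles.

(i) On $\{\sE^N\leq L\}$ we have $\zeta=T$ and $\Xi_T\leq NL$. Put $n:=NL+1$. Lemma \ref{Comp} and the symmetry of $\Pi^n$ give $\tilde P_N\leq c^{-1}\Pi^n$. By Jensen's inequality and Lemma \ref{Gir}(ii),
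$$
H(\tilde P_N|\mW^{\otimes N})\leq\log(c^{-2}\e^n)\leq NL+C.
$$
By \eqref{Sub}, for each $k$ the densities of the $k$-th marginals with respect to $\mW^{\otimes k}$ are uniformly integrable. Along a further subsequence they converge weakly in $L^1$, for all $k$. By de Finetti's theorem there is a probability measure $\pi$ on the space of laws on $\mC$ such that
\begin{align}\label{dF}
\bE_{\tilde P_N}\Phi(x^1,\dots,x^k)\to\int m^{\otimes k}(\Phi)\,\pi(\dif m)
\end{align}
for all $k$ and all bounded \emph{Borel} functions $\Phi$. Taking $\Phi=M\wedge\int_0^T|b_t|^2\dif t$ and letting $M\to\infty$, we get $\int\sE(m)\pi(\dif m)\leq L$.

(ii) For a function $\Phi$ of two variables let
$$
U_N(\Phi):=\frac1{N(N-1)}\sum_{i\neq j}\Phi(x^i,x^j).
$$
If $\Phi$ is bounded, \eqref{dF} with $k=4$ gives
\begin{align}\label{U2}
\bE_{\tilde P_N}U_N(\Phi)^2\to\int m^{\otimes2}(\Phi)^2\pi(\dif m).
\end{align}
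Fix $s<t$, $f\in C^\infty_c(\mR^d)$ and a bounded $\cB_s$-measurable $\chi$. Put
$$
\Phi(x,y):=\chi(x)\Big[f(x_t)-f(x_s)-\int_s^t\big(\tfrac12\Delta f(x_r)+b_r(x,y)\cdot\nabla f(x_r)\big)\dif r\Big].
$$
Define $\Phi_M$ in the same way with $b\1_{\{|b|\leq M\}}$ in place of $b$. On $\{\sE^N\leq L\}$ we have $|U_N(\Phi)-U_N(\Phi_M)|\leq C/M$, and It\^o's formula gives
$$
U_N(\Phi)=\frac1N\sum_i\chi(X^{N,i})\int_s^t\nabla f(X^{N,i}_r)\cdot\dif W^i_r+O(1/N).
$$
The stochastic term has second moment $O(1/N)$ under $\bP$, and hence also after conditioning. By \eqref{U2},
$$
\int m^{\otimes2}(\Phi_M)^2\pi(\dif m)\leq C/M^2.
$$
If $\sE(m)<\infty$, then $m^{\otimes2}(\Phi_M)\to m^{\otimes2}(\Phi)$. So Fatou's lemma gives $m^{\otimes2}(\Phi)=0$ for $\pi$-a.e.\ $m$.

Applying \eqref{U2} to $\chi(x)-\nu(\chi)$, with $\chi$ bounded and $\cB_0$-measurable, shows similarly that $\pi$-a.e.\ $m$ has initial law $\nu$. Using a countable family of test functions, we conclude that $\pi$-a.e.\ $m$ solves the martingale problem for \eqref{SDE} and has finite energy.
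\end{proof}

\section{Propagation of chaos and uniqueness}

For a solution $\mu$ of \eqref{SDE} we introduce the mean field error and its total size:
\begin{align}\label{theta}
\theta^i_t:=u^i_t-B_t(x^i)=\frac1N\sum_{j\neq i}\bar b_t(x^i,x^j)-\frac1NB_t(x^i),\qquad A_t:=\sum_i\int_0^t|\theta^i_s|^2\dif s.
\end{align}
In this section $\sE:=\sE(\mu)<\infty$. By orthogonality and Jensen's inequality,
\begin{align}\label{mean}
\bE_{Q_N}A_T\leq\sE,\qquad \bE_{Q_N}\Xi_T\leq N\sE.
\end{align}
The following theorem is the key step.

\begin{theorem}\label{Key}
There are exchangeable probability measures $\hat P_N$ on $\mC^N$, equivalent to $Q_N$, and stopping times $\tau_N\leq T$ with these properties.
\begin{enumerate}[{\rm (i)}]
\item Under $\hat P_N$, the coordinate process together with $\tau_N$ is a solution of \eqref{PS}, and $\hat P_N(\tau_N<T)\to0$.
\item $H(\hat P_N|Q_N)\leq16^{\sE}$ and $H(Q_N|\hat P_N)\leq\sE/2$.
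\end{enumerate}
\end{theorem}

\begin{proof}
For $L\geq1$ let $\tau:=T\wedge\inf\{t:A_t\geq L\}$, and define $P^L_N$ by
$$
\frac{\dif P^L_N}{\dif Q_N}=\exp\Big(\sum_i\int_0^\tau\theta^i_t\cdot\dif W^\mu_t(x^i)-\frac12A_\tau\Big).
$$
Since $A_\tau\leq L$, this is a probability measure. It is exchangeable, and its initial law is $\nu^{\otimes N}$. Under it the processes
\begin{align}\label{What}
\hat W^i_t:=W^\mu_t(x^i)-\int_0^{t\wedge\tau}\theta^i_s\dif s
\end{align}
are independent Brownian motions. Hence \eqref{PS} holds on $[0,\tau]$, and $\Xi_T<\infty$ a.s.\ by \eqref{mean}.

Put
$$
a_N(t):=\bE_{P^L_N}A_{t\wedge\tau}\leq L.
$$
On the $\sigma$-field of events up to time $t$, the entropy of $P^L_N$ with respect to $Q_N$ equals $a_N(t)/2$. For $s<t$ we have $A_{t\wedge\tau}-A_{s\wedge\tau}\leq(A_t-A_s)\wedge L$, and the right side is measurable for that $\sigma$-field. So \eqref{DV} gives
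\begin{align}\label{iter}
a_N(t)-a_N(s)\leq\tfrac12a_N(t)+\log\bE_{Q_N}\exp\big((A_t-A_s)\wedge L\big).
\end{align}

Let $m:=\lfloor4\sE\rfloor+1$, and choose $0=t_0<\dots<t_m=T$ with $\int_{t_j}^{t_{j+1}}e(t)\dif t\leq1/4$. By \eqref{theta}, the square roots of $A_{t_{j+1}}-A_{t_j}$ and of $A^N(\bar b\1_{[t_j,t_{j+1}]})$ differ by at most
$$
\Big(\frac1{N^2}\sum_i\int_0^T|B_t(x^i)|^2\dif t\Big)^{1/2},
$$
which tends to zero in $Q_N$-probability. Thus \eqref{expmom} and \eqref{iter} yield
$$
\limsup_{N\to\infty}a_N(t_{j+1})\leq2\limsup_{N\to\infty}a_N(t_j)+\log2.
$$
Since $a_N(0)=0$, we obtain
$$
\limsup_{N\to\infty}\bE_{P^L_N}(A_T\wedge L)\leq(2^m-1)\log2<2^m.
$$
This bound does not depend on $L$. We can therefore choose $L_N\to\infty$ so slowly that
$$
\bE_{P^{L_N}_N}(A_T\wedge L_N)\leq2^m\quad\text{for all }N.
$$
Let $\hat P_N:=P^{L_N}_N$, and let $\tau_N$ be the corresponding stopping time. Then $\hat P_N(\tau_N<T)\leq2^m/L_N\to0$ and $H(\hat P_N|Q_N)\leq2^{m-1}\leq16^{\sE}$. Finally, $H(Q_N|\hat P_N)=\frac12\bE_{Q_N}A_{\tau_N}\leq\sE/2$.
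\end{proof}

Every other admissible sequence is close to the one just constructed.

\begin{theorem}\label{Close}
For every admissible sequence, $\bP(\zeta=T)\to1$ and $\|P_N-\hat P_N\|_{TV}\to0$.
\end{theorem}

\begin{proof}
Put
$$
\eps_N:=\bP(\zeta<T,\ \Xi_\zeta<N^2)+\hat P_N(\tau_N<T)+\hat P_N(\Xi_T\geq N^2).
$$
By \eqref{mean}, $Q_N(\Xi_T\geq N^2)\leq\sE/N$. So the last term tends to zero by \eqref{DV} and Theorem \ref{Key}(ii), and hence $\eps_N\to0$.

For a Borel set $G$ let $G':=G\cap\{\Xi_T<N^2\}$. We apply Lemma \ref{Comp} with $n=N^2$, first to the given solution and then to the solution of Theorem \ref{Key}:
\begin{align*}
\bP(X^N\in G,\ \zeta=T)&\geq\Pi^n(G')-\bP(\zeta<T,\ \Xi_\zeta<N^2)\\
&\geq\hat P_N(G'\cap\{\tau_N=T\})-\bP(\zeta<T,\ \Xi_\zeta<N^2)\\
&\geq\hat P_N(G)-\eps_N.
\end{align*}
Taking $G=\mC^N$ gives the first claim. Since $G$ is arbitrary, $\|P_N-\hat P_N\|_{TV}\leq\eps_N$.
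\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}, except for {\rm (iii)} and {\rm (iv)}]
Let $\mu$ have finite energy. Theorem \ref{Key} provides an admissible sequence. By \eqref{DV} and Theorem \ref{Key}(ii), $\hat P_N$ and $Q_N$ are mutually contiguous. With Theorem \ref{Close} this proves (i). By \eqref{Pin} and \eqref{Sub}, the $k$-th marginal of $\hat P_N$ is within $(16^{\sE}k/N)^{1/2}$ of $\mu^{\otimes k}$ in total variation. This proves (ii).

Definition \ref{Def} does not refer to $\mu$. If $\mu'$ is another solution of finite energy, then (ii) applies to $\mu$ and to $\mu'$ with the same admissible sequence. So $P_{N,1}$ converges to both, and $\mu=\mu'$.

By (i) and the law of large numbers for $U$-statistics, $\sE^N\to\sE(\mu)$ in probability. Hence \eqref{apriori} holds. The converse is Theorem \ref{Exist}.
\end{proof}

\section{Fluctuations and the case of infinite energy}

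Suppose first that $\sE=\sE(\mu)<\infty$. Since $\mu\ll\mW$, the Brownian motion $W^\mu$ has the martingale representation property \cite[Theorem III.5.24]{JS}. Let $L^2_0(\mu)$ be the space of centered square integrable functions. Every $\phi\in L^2_0(\mu)$ can be written as
$$
\phi=\phi_0+\int_0^T\psi_t\cdot\dif W^\mu_t,\qquad \|\phi\|^2=\|\phi_0\|^2+\|\psi\|_\cH^2,
$$
where $\phi_0$ is centered and $\cB_0$-measurable, and $\psi$ is predictable. We define
\begin{align}\label{V}
\cV\phi(y):=\langle\psi,\bar b(\cdot,y)\rangle_\cH=\int_0^T\!\!\int\psi_t(x)\cdot\bar b_t(x,y)\mu(\dif x)\dif t.
\end{align}

\begin{lemma}\label{Inv}
$I-\cV$ is invertible on $L^2_0(\mu)$.
\end{lemma}

\begin{proof}
The operator $\cV$ is Hilbert--Schmidt, so it suffices to show that $\phi=\cV\phi$ implies $\phi=0$. The inner integral in \eqref{V} is $\cB_t$-measurable in $y$, and its $L^2(\mu)$-norm is at most $\|\psi_t\|e(t)^{1/2}$. Hence
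$$
F(s):=\int_s^T\|\psi_t\|^2\dif t=\|\phi-\bE_\mu(\phi|\cB_s)\|^2\leq\Big(\int_s^T\|\psi_t\|e(t)^{1/2}\dif t\Big)^2.
$$
Let $s_*:=\inf\{s:F(s)=0\}$. For $s<s_*$ we get $0<F(s)\leq F(s)\int_s^{s_*}e(t)\dif t$, which is impossible for $s$ close to $s_*$. So $s_*=0$. Then $\psi=0$ and $\phi=\cV\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1} {\rm (iii)}]
For $\psi\in\cH$ put
$$
R_N(\psi):=\frac1{\sqrt N}\sum_i\int_0^T\psi_t(x^i)\cdot\theta^i_t\dif t-\frac1{\sqrt N}\sum_j\langle\psi,\bar b(\cdot,x^j)\rangle_\cH.
$$
We claim that $R_N(\psi)\to0$ in $L^1(Q_N)$. By the Cauchy--Schwarz inequality and \eqref{mean}, $\bE_{Q_N}|R_N(\psi)|\leq2\sqrt{\sE}\|\psi\|_\cH$. So we may assume that $\psi$ is bounded. Then
$$
k(x,y):=\int_0^T\psi_t(x)\cdot\bar b_t(x,y)\dif t-\langle\psi,\bar b(\cdot,y)\rangle_\cH
$$
is square integrable and centered in each variable, and by \eqref{theta},
$$
N^{3/2}R_N(\psi)=\sum_{i\neq j}k(x^i,x^j)-\sum_j\langle\psi,\bar b(\cdot,x^j)\rangle_\cH-\sum_i\int_0^T\psi_t(x^i)\cdot B_t(x^i)\dif t.
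$$
Each of the three sums is $O(N)$ in $L^2(Q_N)$. This proves the claim.

By Theorem \ref{Close} it suffices to work under $\hat P_N$. Let $\phi:=(I-\cV)^{-1}\varphi$, with components $\phi_0$ and $\psi$. By \eqref{What}, on $\{\tau_N=T\}$,
$$
\frac1{\sqrt N}\sum_i\varphi(x^i)=\frac1{\sqrt N}\sum_i\phi_0(x^i)+\frac1{\sqrt N}\sum_i\int_0^T\psi_t(x^i)\cdot\dif\hat W^i_t+R_N(\psi).
$$
The first term depends only on the independent initial values, and is asymptotically Gaussian with variance $\|\phi_0\|^2$. The second term is a continuous local martingale whose bracket is $\frac1N\sum_i\int_0^T|\psi_t(x^i)|^2\dif t$. By the law of large numbers and contiguity, this bracket converges in probability to $\|\psi\|_\cH^2$. So the second term is asymptotically Gaussian with this variance, and asymptotically independent of the initial values. The third term tends to zero in probability, again by contiguity. The limiting variance is therefore $\|\phi_0\|^2+\|\psi\|^2_\cH=\|\phi\|^2$.
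\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1} {\rm (iv)}]
We include the label in the initial value. By assumption there is a Borel map $\Psi$ with $x=\Psi(x_0,W^\mu(x))$ for $\mu$-a.e.\ $x$. Put
$$
\omega_N:=(X^{N,1}_0,W^\mu(X^{N,1})),\qquad \omega'_N:=(X^{N,1}_0,W^1).
$$
Then $\bar X=\Psi(\omega_N')$, and by (ii), $X^{N,1}=\Psi(\omega_N)$ with probability tending to one. The law of $\omega'_N$ does not depend on $N$, and the law of $\omega_N$ converges to it in total variation.

On $\{\zeta=T\}$ we have $W^\mu(X^{N,1})-W^1=\int_0^\cdot\theta^1_s\dif s$. This tends to zero uniformly in probability, by contiguity and because $\bE_{Q_N}\int_0^T|\theta^1|^2\dif t\leq\sE/N$. By Lusin's theorem, $\Psi$ is uniformly continuous on a compact set whose probability is arbitrarily close to one. Hence $\Psi(\omega_N)-\Psi(\omega'_N)\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
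We define $\theta$ and $A$ by \eqref{theta}, where now $A$ may be infinite. We divide the proof into two steps.

(i) We show that $A_T\to\infty$ in $Q_N$-probability. Let $I:=\{1,\dots,\lfloor N/2\rfloor\}$ and let $J$ be its complement. Obtain $\bx'$ from $\bx$ by replacing each $x^j$, $j\in J$, with an independent copy $y^j$. For $j\in J$ define a function on $I\times[0,T]$ by
$$
v_j(i,t):=\frac1N\big(b_t(x^i,x^j)-b_t(x^i,y^j)\big).
$$
If $A_T(\bx)\leq r^2$ and $A_T(\bx')\leq r^2$, then $\|\sum_jv_j\|\leq2r$. Given $(x^i)_{i\in I}$, these two events are independent and have the same probability. The law of $(v_j)_{j\in J}$ is invariant under changes of signs. By Jensen's inequality and Lemma \ref{Ball},
$$
Q_N(A_T\leq r^2)^2\leq\bE\big(1\wedge C\Sigma^{-1/2}\big),\qquad \Sigma:=\sum_{j\in J}1\wedge\frac{\|v_j\|^2}{4r^2}.
$$
Let $\Delta(x,y,y'):=\int_0^T|b_t(x,y)-b_t(x,y')|^2\dif t$. Its mean under $\mu^{\otimes3}$ is $2\|\bar b\|^2$, which is infinite by assumption. For fixed $M$ and large $N$,
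$$
\Sigma\geq\frac1{4r^2N^2}\sum_{i\in I}\sum_{j\in J}M\wedge\Delta(x^i,x^j,y^j),
$$
and the right side converges in probability to $\mu^{\otimes3}(M\wedge\Delta)/(16r^2)$. Letting $M\to\infty$ shows that $\Sigma\to\infty$ in probability. This proves the claim.

(ii) Put $\bB:=(B(x^i))_{i\leq N}$ and $\Gamma:=\{\int_0^T|\bB|^2\dif t<\infty\}$, so that $Q_N(\Gamma)=1$. Let $\theta^L:=\theta\1_{\{A_t<L\}}$, so that $\int_0^T|\theta^L|^2\dif t\leq L$ on every path. On $\Gamma$ define
$$
Y:=\int_0^T\theta^L_t\cdot\dif\bx_t-\int_0^T\theta^L_t\cdot\bB_t\dif t,
$$
with a Borel version of the stochastic integral under $\mW^{\otimes N}$. By Lemma \ref{Gir}(i), this version is also valid under $Q_N$, and for any solution of \eqref{PS} continued after $\zeta$ by the increments of its Brownian motions. Let
$$
G:=\Gamma\cap\{A_T\geq L\}\cap\{Y\leq L/2\}.
$$
Under $Q_N$, $Y$ is a Brownian stochastic integral with second moment at most $L$. Hence $Q_N(G)\geq Q_N(A_T\geq L)-4/L$.

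Now consider a solution of \eqref{PS} on the event $\{X^N\in G,\ \zeta=T\}$. There $\Xi_T<\infty$ and $\int_0^T|\bB|^2\dif t<\infty$, so $L\leq A_T<\infty$ and $\int_0^T|\theta^L|^2\dif t=L$. Consequently $Y=L+\int_0^T\theta^L\cdot\dif W$, and the event has probability at most $4/L$. By step (i), we conclude by letting $L=L_N\to\infty$ slowly.
\end{proof}

\section{Rate of convergence}

When the square integrability is uniform in one of the two variables, there is an explicit estimate. Its proof is a cavity argument: we remove a few particles and replace them by independent ones. This is related to the partial Girsanov transforms of \cite{JTT}. Here the entropy is computed under the decoupled law, so no exponential moments are needed.

\begin{theorem}\label{Rate}
Let $\mu$ be a solution of \eqref{SDE} with $B\in\cH$. Let $\tilde b$ be a bounded kernel, and let $\kappa\in L^1(0,T)$ satisfy
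$$
\int|\tilde b_t(x,y)|^2\mu(\dif x)\leq\kappa_t,\qquad \int|\tilde b_t(y,x)|^2\mu(\dif x)\leq\kappa_t\qquad\text{for all }t,y.
$$
Put $\tilde B_t(x):=\int\tilde b_t(x,y)\mu(\dif y)$. Then the particle system with kernel $\tilde b$ satisfies, for $1\leq k\leq N$,
$$
H(\mu^{\otimes k}\,|\,\tilde P_{N,k})\leq k\Big(\frac1N+\frac32\|\tilde B-B\|^2_\cH\Big)\exp\Big(36\int_0^T\kappa_t\dif t\Big).
$$
\end{theorem}

\begin{proof}
Let $f:=\tilde b-\tilde B$ and $\delta_t:=\|\tilde B_t-B_t\|^2_{L^2(\mu)}$. Then
$$
|\tilde B_t|^2\leq\kappa_t,\qquad \int|f_t(x,y)|^2\mu(\dif y)\leq\kappa_t,\qquad \|f_t(\cdot,y)\|^2_{L^2(\mu)}\leq4\kappa_t.
$$
For $0\leq n\leq N$ let $R_n$ be the law of $n$ particles with initial law $\nu^{\otimes n}$ and drifts
$$
\Big(1-\frac1N\Big)\tilde B_t(x^i)+\frac1N\sum_{j\leq n,\,j\neq i}f_t(x^i,x^j).
$$
These drifts are bounded, so $R_n$ is well defined and exchangeable. Moreover, $R_N$ is the law of the particle system. In the Hilbert space $L^2(\mu;\mR^d)$ put
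$$
\xi_j:=f_t(\cdot,x^j),\qquad S_n:=\frac1N\sum_{j\leq n}\xi_j.
$$
Let $H^{n,k}_t$ be the entropy of $R_{n-k}\otimes\mu^{\otimes k}$ with respect to $R_n$, on paths up to time $t$. Set
$$
M_t:=\max_{n\leq N}\bE_{R_n}\|S_n\|^2,\qquad H_t:=\max_{n\leq N}H^{n,1}_t.
$$

(i) We estimate $H^{n,k}_t$ by Lemma \ref{Gir}(iii). For $i\leq n-k$, the two drifts differ by $\frac1N\sum_{j>n-k}f_t(x^i,x^j)$. Under $R_{n-k}\otimes\mu^{\otimes k}$ this has second moment at most $k\kappa_t/N^2$. For $i>n-k$ they differ by
$$
(\tilde B_t-B_t)(x^i)-\frac1N\tilde B_t(x^i)+S_{n-k}(x^i)+\frac1N\sum_{j>n-k,\,j\neq i}f_t(x^i,x^j).
$$
The last sum is orthogonal to the other terms, so the second moment is at most $3\delta_t+3M_t+4\kappa_t/N$. Summing over $i$, we get
\begin{align}\label{cav1}
H^{n,k}_t\leq\frac k2\int_0^t\Big(3M_s+3\delta_s+\frac{5\kappa_s}N\Big)\dif s.
\end{align}

(ii) Let $\Phi:=\langle S_{n-1},\xi_n\rangle$. By exchangeability,
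$$
\bE_{R_n}\|S_n\|^2=\frac nN\bE_{R_n}\langle S_n,\xi_n\rangle\leq\frac{4\kappa_t}N+|\bE_{R_n}\Phi|.
$$
Under $R_{n-1}\otimes\mu$, the variable $\Phi$ has mean zero and second moment at most $4\kappa_tM_t$. Under $R_n$ its second moment is at most $4\kappa_t(2M_t+8\kappa_t/N^2)$. By \eqref{Pin} and \eqref{Hel},
$$
|\bE_{R_n}\Phi|\leq\Big(8\kappa_tH_t\Big(3M_t+\frac{8\kappa_t}{N^2}\Big)\Big)^{1/2}\leq12\kappa_tH_t+\frac{M_t}2+\frac{4\kappa_t}{3N^2}.
$$
Taking the maximum over $n$ gives $M_t\leq24\kappa_tH_t+11\kappa_t/N$.

(iii) Inserting this in \eqref{cav1}, we obtain
$$
H^{n,k}_t\leq k\Big(y_t-\frac1N\Big),\qquad y_t:=\frac1N+\int_0^t\Big(36\kappa_s\Big(H_s+\frac1N\Big)+\frac32\delta_s\Big)\dif s.
$$
The case $k=1$ gives $H_t+1/N\leq y_t$. By Gronwall's inequality,
$$
y_T\leq\Big(\frac1N+\frac32\int_0^T\delta_t\dif t\Big)\exp\Big(36\int_0^T\kappa_t\dif t\Big).
$$
Finally, projecting onto the last $k$ particles gives $H(\mu^{\otimes k}|\tilde P_{N,k})\leq H^{N,k}_T\leq ky_T$.
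\end{proof}

\section{Application to $L^p$-kernels}

We return to the Markovian setting of the introduction.

\begin{proof}[Proof of Theorem \ref{Th3}]
Let $V_t(x)$ be a Borel drift with $\int_0^T\|V_t\|^2_\infty\dif t<\infty$, and let $Y$ solve the corresponding SDE with initial density $\rho_0$. For $\phi\in L^2$, Girsanov's theorem and the Cauchy--Schwarz inequality give
$$
|\bE\phi(Y_t)|\leq\e^{\frac12\int_0^t\|V_s\|_\infty^2\dif s}\int\rho_0(x)\big(\bE\phi^2(x+W_t)\big)^{1/2}\dif x.
$$
Hence $Y_t$ has a density $\rho^Y_t$, and
\begin{align}\label{L2}
\|\rho^Y_t\|_2\leq\e^{\frac12\int_0^t\|V_s\|_\infty^2\dif s}\|\rho_0\|_2.
\end{align}

Put $k_t:=\|h_t\|_2^2+g_t^2$ and $R:=2\|\rho_0\|_2+1$. If $\rho$ and $\rho'$ are probability densities with $L^2$-norms at most $R$, then
\begin{align}\label{en}
\sup_x\Big(\int|b_t(x,y)|\rho(y)\dif y\Big)^2\leq2R^2k_t,\qquad \iint|b_t(x,y)|^2\rho(x)\rho'(y)\dif x\dif y\leq2R^2k_t.
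\end{align}
Choose $T_0>0$ with $8R^2\int_0^{T_0}k_t\dif t\leq1$. Let $\mathcal M$ be the set of laws on $C([0,T_0];\mR^d)$ whose time marginals have densities with $L^2$-norm at most $R$. It is complete for the Hellinger distance. For $m\in\mathcal M$ let $\Psi m$ be the law of the solution with drift $\int b_t(\cdot,y)m_t(\dif y)$ and initial density $\rho_0$. By \eqref{L2} and \eqref{en}, $\Psi m\in\mathcal M$. By Lemma \ref{Gir}(iii), \eqref{Pin}, \eqref{Hel} and \eqref{en},
\begin{align*}
\hel^2(\Psi m,\Psi m')&\leq\hel^2(m,m')\int_0^{T_0}\!\!\iint|b_t(x,y)|^2(\Psi m)_t(\dif x)(m_t+m'_t)(\dif y)\dif t\\
&\leq\tfrac12\hel^2(m,m').
\end{align*}
So $\Psi$ has a fixed point. It solves \eqref{SDE}, and it has finite energy by \eqref{en}. Restarting the construction and using uniqueness, we obtain the maximal solution and the blow-up alternative.

Suppose that $\div_xb_t\geq-c_t$. Then $\div B_t\geq-c_t$, and the same holds for the spatial mollifications $B^\eps$ of $B$. For the linear equation with drift $B^\eps$, the usual energy estimate gives
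$$
\|\rho^\eps_t\|_2^2\leq\e^{\int_0^tc_s\dif s}\|\rho_0\|_2^2.
$$
By Lemma \ref{Gir}(iii), $\rho^\eps_t\to\rho_t$ in $L^1$ for $t<T^*$. So $\rho_t$ obeys the same bound, and $T^*=\infty$. This proves (i).

Under the assumptions of (ii), $B$ is bounded on $[0,T]$ by \eqref{en}. The Gaussian upper bound for diffusions with bounded drift then shows that $\rho$ is bounded. So Theorem \ref{Rate} applies with $\kappa_t=2\|h_t\|_2^2\|\rho_t\|_\infty+2g_t^2$.
\end{proof}

In the counterexample of Theorem \ref{Th4}, one distant particle carries a fine lattice of traps. The other particles are caught at once and must follow its Brownian motion. Since points have zero capacity in $W^{1,p}(\mR^2)$ for $p<2$, such traps cost almost nothing in $L^p$.

For small $\ell>0$ put $\eps:=\e^{-1/\ell}$ and $\Lambda:=\ell^{-2}$. Define a vector field on $\mR^2$ by
$$
v_\ell(y):=-\frac\Lambda\eps\frac{y-a}{|y-a|}\quad\text{if }0<|y-a|<\eps\text{ for some }a\in\ell\mZ^2,
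$$
and $v_\ell(y):=0$ otherwise.

\begin{lemma}\label{Trap}
For all $D,\eta>0$ there is $\ell_0>0$ with the following property. Let $\ell\leq\ell_0$, and let $Y$ be a planar process which satisfies
$$
\dif Y_t=(v_\ell(Y_t)+\beta_t)\dif t+\sqrt2\,\dif W_t
$$
up to a stopping time $\sigma\leq1$, with $\beta$ progressive and $|\beta|\leq D$. Then
$$
\bP\Big(\sup_{t\leq\sigma}|Y_t-Y_0|>\eta\Big)\leq\eta.
$$
\end{lemma}

\begin{proof}
Let $Z_t:=Y_0+\int_0^{t\wedge\sigma}\beta_s\dif s+\sqrt2W_t$. Let $\tau$ be the first time at which ${\rm dist}(Z,\ell\mZ^2)\leq\eps$. Then $Y=Z$ up to $\tau\wedge\sigma$.

If $\beta=0$, It\^o's formula for the Green function of the torus $\mR^2/\ell\mZ^2$ gives
$$
\bE\tau\leq C\ell^2\log(\ell/\eps)\leq C\ell.
$$
By Lemma \ref{Gir}(iii) and \eqref{Pin}, the drift changes the law of $Z$ on $[0,\sqrt\ell]$ by at most $D\ell^{1/4}$ in total variation. So as $\ell\to0$, both $\tau$ and $\sup_{t\leq\tau}|Z_t-Y_0|$ tend to zero in probability, uniformly in $Y$.

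On $\{\tau<\sigma\}$ let $a$ be the lattice point nearest to $Y_\tau$. Put $r:=|y-a|/\eps$ and $\lambda:=\Lambda/8$, and define
$$
F(y):=\begin{cases}\e^{\lambda(r^2-1)},&r\leq1,\\ 1+\lambda(1-r^{-2}),&1\leq r\leq2.\end{cases}
$$
This function is $C^1$ and piecewise $C^2$, so It\^o's formula applies. Let $\mathscr L:=\Delta+(v_\ell+\beta)\cdot\nabla$, and take $\ell$ so small that $D\eps\leq1$ and $\lambda\geq2$. For $r<1$,
$$
\eps^2\mathscr LF\leq\big(4\lambda+4\lambda^2r^2-2\lambda r(\Lambda-D\eps)\big)F\leq4\lambda(1-\lambda r)F\leq4\lambda\e^{-3\lambda/4}.
$$
For $1<r<2$,
$$
\eps^2\mathscr LF\leq\lambda r^{-4}(-4+2D\eps r)\leq0.
$$
Since $\lambda=\ell^{-2}/8$ and $\eps^{-2}=\e^{2/\ell}$, we have $\mathscr LF\leq1$ for small $\ell$. Also $F(Y_\tau)\leq1$. By optional stopping, the probability that $|Y-a|$ reaches $2\eps$ during $[\tau,\sigma]$ is at most $2/(1+3\lambda/4)$, which tends to zero.
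\end{proof}

\begin{proof}[Proof of Theorem \ref{Th4}]
For $x\in\mR^d$ we denote by $x'\in\mR^2$ its first two coordinates. Let $\phi$ be a smooth probability density supported in the unit ball, and let $\eta>0$ be a small constant fixed in step (ii).

(i) \emph{Construction.} Put $N_n:=4^n$, $R_0:=1$ and $z_0:=0$. Suppose that $K_1,\dots,K_{n-1}$ have been defined, and let $D_n:=\sum_{m<n}\|K_m\|_\infty$. Choose $R_n\geq100(R_{n-1}+D_n+10)$ so large that
\begin{align}\label{osc}
N_n\,\bP\Big(\sup_{s,t\leq1}|W_t-W_s|>R_n/100\Big)\leq1/n.
\end{align}
Put $z_n:=10R_ne_1$ and
$$
K_n(x):=N_n\big(v_{\ell}((x+z_n)'),0\big)\1_{\{|x+z_n|\leq R_n\}}.
$$
For $1\leq p<2$ we have $\|K_n\|_p^p\leq C_n\ell^{-6}\e^{-(2-p)/\ell}$. So we can choose $\ell=\ell_n$ such that $\|K_n\|_p\leq\eta2^{-n}$ for $1\leq p\leq2-1/n$, and such that Lemma \ref{Trap} holds with drift bound $D_n+10$ and error $1/n$. Define
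$$
K:=\sum_{n\geq1}K_n,\qquad \rho_0:=\tfrac23\phi+\sum_{n\geq1}4^{-n}\phi(\cdot-z_n).
$$
Then $K$ is locally bounded, it lies in $L^p$ for every $1\leq p<2$, and $\|K\|_1\leq\eta$. The support of $K_n$ is contained in $\{x_1<0\}\cap\{9R_n\leq|x|\leq11R_n\}$.

(ii) \emph{Well-posedness.} System \eqref{PS} has a unique strong solution up to explosion \cite{Ve}. While all particles lie in the ball of radius $4R_n$, their drifts are bounded by $D_n\leq R_n/100$. Almost surely, for large $n$ the initial positions and the Brownian oscillations are smaller than $R_n$. So there is no explosion.

For small $\eta$, the Duhamel map of the Fokker--Planck equation associated with \eqref{SDE} is a contraction on the ball of radius $2\|\rho_0\|_\infty$ in $L^\infty([0,1]\times\mR^d)$. Its fixed point $\rho$ defines a drift bounded by $2\eta\|\rho_0\|_\infty\leq1$. The diffusion with this drift has bounded densities, which solve the same linear equation and therefore equal $\rho$. Its law $\mu$ is the required solution.

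(iii) \emph{Capture.} Let $N=N_n$. Say that a particle has level $m$ if it starts in the unit ball around $z_m$. Let $\Omega_n$ be the event that particles $1$ and $2$ have level $0$, exactly one particle has level $n$, and no particle has a higher level. We call the particle of level $n$ the leader, and denote its index by $J$. Then
$$
\bP(\Omega_n)=\tfrac49(N-2)4^{-n}\big(1-\tfrac434^{-n}\big)^{N-3}\to c_0:=\tfrac49\e^{-4/3}.
$$
We now work conditionally on the initial values, on $\Omega_n$. All particles other than the leader start within distance $R_n/5$ of the origin. Let $\sigma$ be the first time at which one of them reaches distance $3R_n$ from the origin, or the leader reaches distance $R_n/4$ from $z_n$. The location of the supports shows that, before $\sigma$:
\begin{itemize}
\item the leader has no drift;
\item the other particles act on one another only through the $K_m$ with $m<n$, and the resulting drifts are bounded by $D_n$;
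\item the leader acts on the others only through $K_n$, and only on those within distance $2R_n$ of the origin.
\end{itemize}
Hence $\sigma>1$ whenever all Brownian oscillations are at most $R_n/100$. By \eqref{osc}, this has probability at least $1-1/n$.

For $i=1,2$ let $Y^i_t:=X^{N,i}_t-X^{N,J}_t+z_n-\alpha te_1$, so that $|Y^i_0|\leq2$. Up to $\sigma$, and as long as $|Y^i|<R_n$, the planar process $(Y^i)'$ satisfies the equation of Lemma \ref{Trap} with $|\beta|\leq D_n+10$. The remaining coordinates of $Y^i$ have no drift. So with conditional probability at least $1-3/n$, both $Y^1$ and $Y^2$ stay in the ball of radius $R_n$ up to time $1$, and
\begin{align}\label{follow}
\big|e_1\cdot(X^{N,i}_1-X^{N,i}_0-W^J_1)-\alpha\big|\leq1/n,\qquad i=1,2.
\end{align}

(iv) \emph{Conclusion.} Let $\alpha=0$. For $\delta>0$ consider the closed set
$$
F_\delta:=\{(x,y):|e_1\cdot(x_1-x_0-y_1+y_0)|\leq\delta\}
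$$
of pairs of paths. By \eqref{follow}, $\limsup_NP_{N,2}(F_\delta)\geq c_0$ for every $\delta$. On the other hand, $\mu\otimes\mu(F_\delta)\to0$ as $\delta\to0$, because $\mu\ll\mW$. By the portmanteau theorem, $P_{N,2}$ does not converge weakly to $\mu\otimes\mu$.

Let $\alpha=10$, and consider the closed set of paths $F:=\{x:e_1\cdot(x_1-x_0)\geq9\}$. Given the initial values, $e_1\cdot W^J_1\geq0$ with probability $1/2$. So \eqref{follow} gives $\limsup_NP_{N,1}(F)\geq c_0/2$. Since the drift of $\mu$ is bounded by one,
$$
\mu(F)\leq\bP(e_1\cdot W_1\geq8)<c_0/2.
$$
Hence $P_{N,1}$ does not converge weakly to $\mu$.
\end{proof}

\end{document}
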